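\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rr}{\mathfrak r}

\begin{document}
\title[Volume comparison at the critical exponent]{Volume comparison and almost flat manifolds under $L^{n/2}$-curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend two basic theorems of comparison geometry to the critical integral bound on the curvature tensor, in all dimensions $n\geq 3$. No Sobolev inequality, Ricci bound or non-collapsing condition is assumed.

Theorem \ref{A} is an inequality of Bishop-Gromov type whose error term is $\int|Rm|^{n/2}$. It implies that a complete manifold on which this integral is finite has at most Euclidean volume growth.

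Theorem \ref{B} shows that a closed manifold is an infranilmanifold if the mean value of $\diam^n|Rm|^{n/2}$ lies below a dimensional constant. It also covers pinching to the other space forms. The exponent $n/2$ cannot be lowered in either theorem.

Both proofs use Theorem \ref{C}, a smoothing result at a variable scale. There we control distances by adapting the tubular averaging of Streets and Zerg\"ange to collapsed, locally defined Ricci flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Many theorems of comparison geometry survive when a pointwise curvature bound is replaced by a bound in $L^p$. In dimension $n$ the scale invariant exponent is $p=n/2$. For larger $p$ the hypothesis improves on small balls, and the errors made on different scales can be summed. For smaller $p$ one can insert arbitrary topology at almost no cost. This work concerns the remaining case $p=n/2$.

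The theory for $p>n/2$ goes back to Gallot \cite{Ga} and D. Yang \cite{Ya}. In \cite{PW}, Petersen and Wei proved a relative volume comparison theorem whose error term is an $L^p$-norm of the negative part of the Ricci curvature. In \cite{DPW}, Dai, Petersen and Wei extended the almost flat manifold theorem of Gromov and Ruh \cite{Gr1,Ru}, and the classical pinching theorems, to volume normalized $L^p$-bounds on the curvature tensor.

In \cite[Section 9]{Au}, Aubry showed that smallness of the Ricci defect in $L^{n/2}$ gives no such control. For the full curvature tensor there are positive results at $p=n/2$, but those known to us assume some control of all small balls. Tian and Viaclovsky \cite{TV} bound the volume growth from above, given a lower volume bound and pointwise curvature decay. Chen, Wei and Ye \cite{CWY} prove an almost flat manifold theorem in which $\|Rm\|_{L^{n/2}}$ is small relative to the Sobolev constant. The smoothing theorems in \cite{CCL,CHL,Ma,LL,CM} assume a Sobolev inequality or an entropy bound.

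In \cite{St}, Streets smoothed $4$-manifolds with small $L^2$-curvature by the gradient flow of $\int|Rm|^2$, assuming a lower bound on the volume of every small ball. In \cite{Ze}, Zerg\"ange derived two-sided distance estimates for this flow and deduced Gromov-Hausdorff convergence to flat manifolds under the same assumption.

Our first theorem shows that volume comparison does hold at the critical exponent.

\begin{theorem}\label{A}
For $n\geq3$ there is a constant $C(n)$ with the following property. If $B(x,2R)$ is a relatively compact ball in a Riemannian $n$-manifold and $0<r\leq R$, then
\begin{equation}\label{BG}
\frac{\Vol B(x,R)}{R^n}\leq C\,\frac{\Vol B(x,r)}{r^n}+C\int_{B(x,2R)}|Rm|^{n/2}\,dV .
\end{equation}
In particular, every complete Riemannian $n$-manifold satisfies
\[
\Vol B(x,R)\leq C(n)\Big(1+\int_M|Rm|^{n/2}\,dV\Big)R^n .
\]
\end{theorem}

The second theorem is the endpoint case of the integral pinching theorems. Here $I$ is the curvature tensor of constant sectional curvature $1$. Closed manifolds are assumed to be connected.

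\begin{theorem}\label{B}
For $n\geq 3$ and $D>0$ there are $\epsilon(n),\epsilon(n,D)>0$ such that the following holds for every closed $(M^n,g)$ with $\diam M\leq D$.
\begin{enumerate}
\item[(a)] If $D^n\int_M|Rm|^{n/2}dV\leq\epsilon(n)\Vol M$, then $M$ is diffeomorphic to an infranilmanifold.
\item[(b)] If $\kappa=\pm1$ and $\int_M|Rm-\kappa I|^{n/2}dV\leq\epsilon(n,D)\Vol M$, then $M$ carries a metric of constant curvature $\kappa$.
\end{enumerate}
\end{theorem}

We also obtain \cite[Theorem 1.1]{Ze} in all dimensions $n\geq3$, with a lower bound on the total volume only (Corollary \ref{flat}).

The exponent is optimal. Form the connected sum of a flat torus with any closed manifold, and shrink the new summand and its neck by a factor $s$. Then $\int|Rm|^p=O(s^{n-2p})$, so Theorem \ref{B}(a) fails for $p<n/2$. If the summand contains a long cylinder, the scale invariant $L^p$-version of \eqref{BG} fails as well. We do not know whether $|Ric|$ can replace $|Rm|$ in \eqref{BG} for $n\geq4$.

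The main tool is the following smoothing theorem.

\begin{theorem}\label{C}
For $n\geq3$ and $\delta\in(0,1)$ there is $\epsilon(n,\delta)>0$ with the following property. Let $(M^n,g)$ be closed, let $\rr:M\to(0,\infty)$ be $1$-Lipschitz, and suppose that
\begin{equation}\label{morrey}
r^n\int_{B_g(x,r)}|Rm_g|^{n/2}dV_g\leq\epsilon\Vol_gB_g(x,r)\qquad\text{for all }x\in M,\ 0<r<\rr(x).
\end{equation}
Then there is a smooth metric $h$ on $M$ such that:
\begin{enumerate}
\item[(i)] $|\nabla^jRm_h|\leq\delta\,\rr^{-2-j}$ for $0\leq j\leq5$;
\item[(ii)] $|d_h(x,z)-d_g(x,z)|\leq\delta\,(\rr(x)+d_g(x,z))$ for all $x,z\in M$;
\item[(iii)] $\Vol_gE\leq C(n)\Vol_hE^+$ and $\Vol_hE\leq C(n)\Vol_gE^+$ for every open set $E$, where $E^+=\bigcup_{x\in E}B_g(x,\rr(x)/4)$.
\end{enumerate}
If $\rr$ is constant, then $h=g(T)$, where $g(t)$ is the Ricci flow starting at $g$, $c(n,\delta)\rr^2\leq T\leq\rr^2$, and $|Rm|\leq\delta/t$ on $(0,T]$.
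\end{theorem}

Theorem \ref{C} is proved in Section \ref{s2}. A bound $|Rm|\leq\delta/t$ is not integrable in time, so it does not control lengths. Following \cite[Section 3]{St} and \cite[Section 2]{Ze}, we compare the speed of the metric along a geodesic with its average over a tube which is slightly thinner than the smoothing scale. Those works use the energy identity of a gradient flow and an injectivity radius bound. We replace the first by Lemma \ref{weight}. We avoid the second by averaging over balls and using only ratios of volumes.

In Section \ref{s3} we smooth an arbitrary metric away from the balls on which \eqref{morrey} fails. Ordinary comparison then bounds the volume growth away from these balls, but with an exponent slightly above $n$. We remove this loss by a dichotomy. On each scale, either the growth is strictly slower than Euclidean, or the region is close to a cone over a spherical space form. In the second case the volume ratio is determined by a fundamental group, so it cannot drift. This step is related to the neck theorem of Anderson and Cheeger \cite{AC} and to the almost rigidity of volume cones \cite{CC}. Section \ref{s4} contains the proof of Theorem \ref{B}. The results that we quote are stated in Appendix \ref{aux}.

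\section{Distance control under collapsed Ricci flows}\label{s2}

From now on $q=n/2>1$. Constants $c,C$ depend only on $n$ unless we say otherwise.

\subsection{Propagation of the curvature integral}
If $|Rm|\leq\alpha/t$, the direct estimate for $\frac d{dt}\log\int|Rm|^q$ is $C\alpha/t$, which cannot be integrated from $t=0$. A bounded correction factor removes this term. Related supersolutions are used for semilinear heat equations, see \cite{RS}.

\begin{lem}\label{weight}
Given $c_0\geq1$ there is $\alpha(n,c_0)>0$ with the following property. Along a Ricci flow, let $y>0$ be a smooth function and $b\geq0$ a constant such that
\[
(\partial_t-\Delta)y\leq c_0y(y+b),\qquad|\mathrm{scal}|\leq c_0(y+b),\qquad ty\leq2\alpha .
\]
Then $w=y^q(1-\sqrt{ty})$ satisfies $y^q/2\leq w\leq y^q$. Moreover, for every time independent Lipschitz function $\phi$ with compact support and $t>0$,
\[
\frac d{dt}\int\phi^2w\,dV_t\leq C(n,c_0)\int(|\nabla\phi|^2+b\phi^2)\,y^q\,dV_t .
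\]
\end{lem}

\begin{proof}
Write $w=W(t,y)$. For small $\alpha$ we have $y^q/2\leq W\leq y^q$ and
\[
0\leq W_y\leq qy^{q-1},\qquad W_{yy}\geq\tfrac12q(q-1)y^{q-2},\qquad
W_t=-\frac{y^{q+1}}{2\sqrt{ty}}\leq-\frac{y^{q+1}}{\sqrt{8\alpha}} .
\]
The derivative in question is at most
\[
\int\phi^2\big(W_t+W_y\Delta y+(q+1)c_0y^q(y+b)\big)\,dV_t .
\]
For small $\alpha$ the term $W_t$ absorbs $(q+1)c_0y^{q+1}$. Integration by parts and Young's inequality give
\[
\int\phi^2W_y\Delta y\leq\int|\nabla\phi|^2\,W_y^2/W_{yy}\leq C\int|\nabla\phi|^2y^q .\qedhere
\]
\end{proof}

\begin{lem}\label{local}
There is $\alpha(n)>0$ such that the following holds. Let $g(t)$ be a Ricci flow on $U\times[0,4]$ with $|Rm|\leq\alpha/t$. If $L\geq1$ and $B=B_1(x,L)\Subset U$, then for all $t\in[0,4]$
\[
\int_{B_1(x,L/2)}|Rm_{g(t)}|^q\,dV_t\leq C\int_B|Rm_{g(0)}|^q\,dV_0+CL^{-18n}\Vol_1B .
\]
\end{lem}

\begin{proof}
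For small $\iota>0$ the function $y=(|Rm|^2+\iota^2)^{1/2}$ satisfies the assumptions of Lemma \ref{weight} with $b=0$ and $c_0=c_0(n)$. Put $\xi=(1-d_1(x,\cdot)/L)_+$ and $\phi=\xi^{9n}$. Integrating the flow equation from time $1$ gives, for small $\alpha$,
\[
|\nabla\phi|_{g(t)}^2\leq Ct^{-1/4}L^{-2}\xi^{18n-2},\qquad dV_t\leq Ct^{-1/4}dV_1 .
\]
Where $L^2\xi^2\geq\sqrt t$, we get $|\nabla\phi|^2\leq Ct^{-3/4}\phi^2$. On the rest of $B$ we use $y\leq 2\alpha/t$ and get $|\nabla\phi|^2y^qdV_t\leq CL^{-18n}t^{4n-1}dV_1$. Thus $Y(t)=\int\phi^2w\,dV_t$ satisfies
\[
Y'\leq Ct^{-3/4}Y+CL^{-18n}\Vol_1B .
\]
Apply Gronwall's inequality and let $\iota\to0$.
\end{proof}

\subsection{Tubular averaging}
Fix a closed manifold $(M,g)$. If $h$ is a metric on an open set $U\subseteq M$, then $d_h$ is measured by curves in $U$. It is infinite if there is no such curve.

\begin{defi}
The metric $h$ is \emph{$(\tau,r)$-close to $g$ at $x$} if $B_g(x,2r)\Subset U$,
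\[
|\min\{d_h(x,z),r\}-\min\{d_g(x,z),r\}|\leq\tau r\qquad\text{for all }z\in M,
\]
and $\Vol_{g'}B_g(x,r)\leq(1+\tau)5^n\Vol_{g''}B_g(x,r/5)$ for all $g',g''\in\{g,h\}$.
\end{defi}

For $\tau\leq1/10$ this notion has three elementary properties.

(P1) A metric which is $(1+\tau)$-bi-Lipschitz to $h$ near $\overline{B_g(x,2r)}$ is $(C\tau,r)$-close to $g$ at $x$. Indeed, curves from $x$ of $h$-length less than $(1-\tau)r$ stay in $B_g(x,r)$.

(P2) Suppose that $h$ is $(\tau,r(p))$-close to $g$ at every point $p$ of a curve $\gamma$ from $x$ to $z$, where $\inf_\gamma r>0$. Cutting $\gamma$ successively into arcs of length $r(p)/2$ gives
\[
d_h(x,z)\leq(1+2\tau)\operatorname{Length}_g(\gamma)+\tau\sup\nolimits_\gamma r .
\]
The same holds with $g$ and $h$ interchanged.

(P3) Suppose that $h$ is $(\tau,r(p))$-close to $g$ at every point $p$ of an open set $E$, with $r$ bounded. By Vitali's covering lemma,
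\[
\Vol_{g'}E\leq2\cdot5^n\Vol_{g''}\Big(\bigcup_{p\in E}B_g(p,r(p)/5)\Big)\qquad\text{for }g',g''\in\{g,h\}.
\]

\begin{lem}\label{tube}
Let $\eta>0$ be small, depending on $n$. Let $g(t)$ be a Ricci flow on $U\times[0,1]$ with $g(0)=g$. Suppose that $B=B_1(x,10)\Subset U$ and that, with $v=\Vol_1B_1(x,1)$,
\[
|Rm|\leq\eta/t,\qquad\int_B|Rm|^q\,dV_t\leq\eta^qv\qquad\text{for }0<t\leq1 .
\]
Then $g(1)$ is $(C\eta,1)$-close to $g$ at $x$.
\end{lem}

\begin{proof}
We have $t^{C\eta}g(1)\leq g(t)\leq t^{-C\eta}g(1)$. Hence Lemma \ref{shi} gives $|\nabla Rm|\leq C\eta t^{-3/2}$ on $B_1(x,4)$. Put $a=1/(4n)$ and choose the tube radius $r=t^{1/2+a}$. For $p\in\overline{B_1(x,3)}$ we have
\[
B_1(p,t^{C\eta}r)\subseteq B_t(p,r)\subseteq B_1(x,4).
\]
The Bishop-Gromov inequality at time $1$ therefore yields $\Vol_tB_t(p,r)\geq ct^{C\eta}r^nv$. Comparing $|Rm|(p)$ with its average over this ball, we obtain
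\begin{equation}\label{avg}
|Rm|(p,t)\leq C\Big(\frac{t^{-C\eta}}{r^nv}\int_{B_t(p,r)}|Rm|^q\,dV_t\Big)^{1/q}+C\eta\,t^{a-1}.
\end{equation}

Let $Z$ be a nonempty closed set containing $Z_0=M\setminus B_1(x,3)$, and let $\ell(t)=d_t(x,Z)$. This function is Lipschitz on $[0,1]$, and $\ell(1)\leq3$. The distance is realized by a geodesic $\gamma$ in $\overline{B_1(x,3)}$, and $|\ell'|\leq C\int_\gamma|Rm|$ wherever $\ell$ is differentiable.

Since $\gamma$ is minimizing, a given point lies in $B_t(\gamma(s),r)$ only for arc length parameters $s$ in an interval of length $2r$. So \eqref{avg}, H\"older's inequality and Fubini's theorem give
\[
|\ell'|\leq C\eta\,\ell^{1-1/q}\big(t^{-C\eta}r^{1-n}\big)^{1/q}+C\eta\,t^{a-1}\ell\leq C\eta\,t^{a-1}(1+\ell).
\]
In the last step we used $(1+2a)(1-1/n)<1-2a$ and $C\eta\leq a$. The factor $t^{a-1}$ is integrable, so $|\ell(1)-\ell(0)|\leq C\eta$.

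If $Z_0\neq\emptyset$, the choice $Z=Z_0$ shows that $d_g(x,Z_0)\geq3-C\eta$. In all cases $B_g(x,2)\Subset U$, and the choice $Z=Z_0\cup\{z\}$ gives
\[
|\min\{d_g(x,z),2\}-\min\{d_1(x,z),2\}|\leq C\eta .
\]
For the volume forms we have
\[
\int_B|dV_1-dV_0|\leq C\int_0^1\!\!\int_B|Rm|\,dV_t\,dt\leq C\int_0^1(\eta^qv)^{1/q}(t^{-C\eta}v)^{1-1/q}dt\leq C\eta v .
\]
By Bishop-Gromov, both volumes of $B_g(x,1)$ are thus at most $(1+C\eta)v$, and both volumes of $B_g(x,1/5)$ are at least $(5^{-n}-C\eta)v$.
\end{proof}

\subsection{Induction on scales}
We construct a flow on a decreasing family of domains, in the manner of Hochard \cite{Ho} and Simon and Topping \cite{ST}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $L=L(n,\delta)$ be large, and put $\eta=L^{-8}$ and $\epsilon=L^{-17n}$. The constants $c,C$ below do not depend on $L$. For a small $r_0>0$ define
\[
r_k=2^kr_0,\qquad t_k=r_k^2,\qquad U_k=\{\rr>10Lr_k\}.
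\]
We prove the following statement by induction on $k$.

\smallskip
$(H_k)$ \emph{There is a Ricci flow on $U_k\times[0,t_k]$ with $g(0)=g$ and $|Rm|\leq\eta/t$, which agrees with the earlier flows on their common domains. The metric $g(t_k)$ is $(\sqrt\eta,r_k/2)$-close to $g$ at every point where $\rr>11Lr_k$.}
\smallskip

If $r_0$ is small, depending on $g$ and $\rr$, then $\rr>20Lr_0$ everywhere and $(H_0)$ follows from short time existence. Assume $(H_k)$, rescale so that $r_k=1$, and let $x\in U_{k+1}$. Then $g(1)$ is close to $g$ at all points of $B_g(x,9L)$. By (P2),
\[
B_1(x,L)\subseteq B_g(x,2L),\qquad B_g(x,2L+1)\subseteq B_1(x,3L),\qquad B_1(x,4L)\Subset U_k .
\]
Put $v=\Vol_1B_1(x,1)$. Since $\eta L^2\leq1$, Bishop-Gromov gives $\Vol_1B_1(x,3L)\leq CL^nv$. Hence $\Vol_gB_g(x,2L)\leq CL^nv$ by (P3), and \eqref{morrey} implies
\[
\int_{B_1(x,L)}|Rm_g|^q\,dV_g\leq C\epsilon v .
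\]

Apply Lemma \ref{hochard} to $(U_k,g(1))$ with $r=L$. For large $L$ it extends the flow to time $4$, with $|Rm|\leq CL^{-2}\leq\alpha/4$ on $[1,4]$. The extension is defined on an open set containing $B_1(x,2L)$ for every $x\in U_{k+1}$. Lemma \ref{local} now gives
\begin{equation}\label{small}
\int_{B_1(x,L/2)}|Rm|^q\,dV_t\leq C(\epsilon+L^{-17n})v\leq\eta^{2n}v\qquad\text{for }0\leq t\leq4 .
\end{equation}

Suppose that $|Rm|(x,t)>\eta/4$ for some $t\in[1,4]$. By Lemma \ref{shi}, $|Rm|>\eta/8$ on a ball of radius $c\eta$ about $x$. This ball has volume at least $c\eta^nv$. The integral in \eqref{small} is then at least $c\eta^{3n/2}v$, which is impossible for large $L$. Thus $|Rm|\leq\eta/t$ on $U_{k+1}\times(0,4]$.

By \eqref{small} and Lemma \ref{tube}, $g(1)$ is $(C\eta,1)$-close to $g$ at $x$. If $\rr(x)>22L$, then (P1) shows the same for $g(4)$. Since $C\eta\leq\sqrt\eta$, this proves $(H_{k+1})$.

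It remains to join the time slices. On $U_{k+1}$, let $\psi_k$ be the mollification \eqref{moll} of the characteristic function of $\{\rr>30Lr_k\}$, taken with radius $r_k$ and metric $g(t_k)$. By (P2), $\psi_k=0$ where $\rr<29Lr_k$, and $\psi_k=1$ where $\rr>31Lr_k$. Extend $\psi_k$ by zero, and define $h$ by the finite sum
\[
h=g(t_0)+\sum_{k\geq0}\psi_k\big(g(t_{k+1})-g(t_k)\big).
\]
On $\{16Lr_k<\rr<58Lr_k\}$ this equals $g(t_k)+\psi_k(g(t_{k+1})-g(t_k))$. By Lemma \ref{shi} and the flow equation, on this set
\[
r_k^{2+j}|\nabla^jRm_{g(t_k)}|+r_k^j|\nabla^j(h-g(t_k))|\leq C(n,j)\eta ,
\]
with norms and derivatives taken in $g(t_k)$.

Every point $x$ satisfies $20Lr_k<\rr(x)\leq40Lr_k$ for some $k$. At $x$ we get $|\nabla^jRm_h|\leq C\eta L^7\rr^{-2-j}$ for $j\leq5$, which proves (i). By (P1), $h$ is $(C\sqrt\eta,r_k/2)$-close to $g$ at $x$. So (iii) follows from (P3).

For (ii), put $\tau=C\sqrt\eta$ and note that $r(p)\leq\rr(x)+d_g(x,p)$. Applying (P2) to a minimizing $g$-geodesic gives $d_h\leq(1+3\tau)d_g+\tau\rr(x)$. Applying it to all initial segments of a minimizing $h$-geodesic gives $(1-\tau)d_g\leq(1+2\tau)d_h+\tau\rr(x)$. These inequalities imply (ii).

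Finally, if $\rr$ is constant, then every $U_k$ is $M$ or empty, and every $\psi_k$ is identically $0$ or $1$. This proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

We first estimate the volume growth of a metric which is almost flat on the scale of the distance to finitely many balls.

\begin{prop}\label{hardy}
There is $\eta(n)>0$ with the following property. Let $(M^n,h)$ be closed, $n\geq3$. Given finitely many points $x_i$ and radii $r_i>0$, put
\[
\rho=\min_i\big(d(\cdot,x_i)^2+r_i^2\big)^{1/2}.
\]
Suppose that $|\nabla^jRm|\leq\eta\rho^{-2-j}$ for $0\leq j\leq5$. If $S\neq\emptyset$ and $\rho\leq R$ on $S$, then
\[
\Vol N_R(S)\leq CR^n\sum_{i\in J}r_i^{-n}\Vol B(x_i,r_i/4),\qquad J=\{i:d(x_i,S)+r_i<5R\}.
\]
\end{prop}

The proof occupies the next three subsections.

\subsection{The defect measure}
The function $\rho$ is $1$-Lipschitz. Let $u=\rho^2/2$, and let $E_i$ be the set where the $i$-th term realizes the minimum.

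Consider a minimizing geodesic of length $\ell$ from $x_i$ to $x\in E_i$. At arc length $s$ we have $\rho\geq\rho(x)-(\ell-s)\geq s$, so the sectional curvatures there are at least $-\eta/s^2$. Insert $s/\ell$ times a parallel field into the second variation formula. This gives
\begin{equation}\label{hess}
\nabla^2u\leq(1+\eta)h
\end{equation}
in the barrier sense. In particular, $u$ is semiconcave.

The same estimate on initial segments shows that the volume element in polar coordinates, divided by $s^n$, is nonincreasing along this geodesic. Hence
\[
\Vol(E_i\cap B(x_i,\ell))\leq(4\ell/r_i)^{n+1}\Vol B(x_i,r_i/4)\qquad\text{for }\ell\geq r_i/4.
\]
Put $dm=\rho^{-n}dV$ and $\sigma=1-|\nabla\rho|^2$. Then $\sigma=r_i^2/\rho^2$ almost everywhere on $E_i$. Summing over dyadic annuli, we find
\begin{equation}\label{source}
\int_{E_i}\sigma\,dm\leq Cr_i^{-n}\Vol B(x_i,r_i/4).
\end{equation}

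Define the scale invariant measures
\[
\nu=\rho^{-n}\big(n(1+\eta)\,dV-\Delta u\big)+\sigma m,\qquad\lambda=\nu-n\eta\,m .
\]
By \eqref{hess}, both summands of $\nu$ are nonnegative. The distributional divergence of $\rho^{-n}\nabla u$ is $(n+1)\sigma m-\lambda$. Thus, for every Lipschitz function $\phi$,
\begin{equation}\label{flux}
\int\phi\,d\lambda=(n+1)\int\phi\,\sigma\,dm+\int\rho\,\langle\nabla\rho,\nabla\phi\rangle\,dm .
\end{equation}
Our task is to control the term $-n\eta\,m$ in $\lambda$.

Let $W(x,K)$ be the ball of radius $K$ about $x$ in the length metric $\rho^{-2}h$. On this ball, $e^{-K}\leq\rho/\rho(x)\leq e^K$ and $d(x,\cdot)\leq e^K\rho(x)$. By Bishop-Gromov on the balls $B(z,\rho(z)/2)$, the measure $m$ is doubling on the balls $W(x,K)$ for $K$ in any bounded range. The doubling constant depends only on $n$ and on this range. We put
\[
a_K(x)=\nu(W(x,K))\,/\,m(W(x,K)).
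\]

\subsection{Necks}
Let $A_x$ be the component of $\{\rho(x)/2<\rho<2\rho(x)\}$ that contains $x$. Note that $W(x,1/2)\subseteq A_x$.

\begin{lem}\label{neck}
For $0<\gamma\leq1/10$ there is $\beta(n,\gamma)>0$ such that the following holds whenever $a_{10}(x)\leq\beta$ and $\eta\leq\beta$.

We have $A_x\subseteq W(x,5)$, and $\sigma\leq\gamma$ almost everywhere on $A_x$. The map $\rho:A_x\to(\rho(x)/2,2\rho(x))$ is a topologically trivial bundle. Its fibre $\Sigma$ is closed and connected and has finite fundamental group. With $\vartheta=\Vol(S^{n-1})/|\pi_1\Sigma|$, we have
\[
\big|m(A_x\cap\{s<\rho<s'\})-\vartheta\log(s'/s)\big|\leq\gamma\vartheta\qquad\text{for }\rho(x)/2\leq s<s'\leq2\rho(x).
\]
\end{lem}

\begin{proof}
Rescale so that $\rho(x)=1$. We write $o(1)$ for quantities which tend to zero uniformly as $\beta\to0$.

Let $z\in W(x,8)$ and $s=\rho(z)/6$. Pull $h$ and $u$ back by $\exp_z$ to $B(0,3s)\subseteq T_zM$. By the Jacobi equation, the pulled back metric is $o(1)$-close to the Euclidean one in $C^5$.

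If some point has $N$ preimages in $B(0,s)$, then path lifting gives every point of $B(z,s)$ at least $N$ preimages in $B(0,3s)$, as in \cite{CGT}. Hence $N\leq C/\Vol B(z,s)$. By doubling, the lift of $\nu$ therefore has mass at most $C\beta$ on $B(0,s)$.

Consider any uniform limit $u_\infty$ of these lifts of $u$ as $\beta\to0$. It satisfies $\nabla^2u_\infty\leq\mathrm{Id}$ and $\Delta u_\infty=n$, so $\nabla^2u_\infty=\mathrm{Id}$. The lifts are uniformly semiconcave and the limit is smooth. Thus their gradients, where defined, converge locally uniformly. Since $\sigma m\leq\nu$, we also get $|\nabla u_\infty|^2=2u_\infty$.

Mollify $u$ by \eqref{moll} with a small fixed radius. Subtract the constant which this operation adds to $|v|^2/2$ on $\mathbb R^n$, and call the result $\tilde u$. The preceding paragraph shows that almost everywhere on $W(x,8)$
\[
|\tilde u-u|+|\nabla\tilde u-\nabla u|+|\nabla^2\tilde u-h|+\sigma=o(1).
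\]
By the Gauss equation, the level set of $\tilde u$ through $x$ has sectional curvature $1+o(1)$ in $W(x,8)$. Its dimension is at least $2$. By the Bonnet-Myers argument, its component $\Sigma$ through $x$ is closed, has diameter at most $\pi+o(1)$, and stays in this region. Klingenberg's injectivity radius estimate and Jacobi field comparison show that the universal cover of $\Sigma$ has volume $\Vol(S^{n-1})+o(1)$. So $\Sigma$ has area $(1+o(1))\vartheta$.

The flow of $\nabla\tilde u$ embeds $\Sigma\times[-1,1]$ in $W(x,5)$. Along the flow lines, $\log\rho$ increases at the rate $1+o(1)$. The divergence of $\nabla\tilde u$ is $n+o(1)$, so $m$ is $1+o(1)$ times the product measure. The part of the image where $1/2<\rho<2$ is connected, open and relatively closed in $\{1/2<\rho<2\}$. It therefore equals $A_x$, and all assertions follow.
\end{proof}

\subsection{Absorbing the error}
\begin{proof}[Proof of Proposition \ref{hardy}]
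Put $\zeta=5R-d(\cdot,S)-2\rho$. This function is $3$-Lipschitz and positive on $N_R(S)$. Almost everywhere,
\[
\langle\nabla\rho,\nabla\zeta\rangle\leq|\nabla\rho|-2|\nabla\rho|^2\leq-1+2\sigma .
\]
Let $Q=\int_{\{\zeta>0\}}\rho\,dm$. Then \eqref{flux} gives
\begin{equation}\label{upper}
\int\zeta_+\,d\lambda\leq-Q+CR\int_{\{\zeta>0\}}\sigma\,dm .
\end{equation}
We shall prove that
\begin{equation}\label{lower}
\int\zeta_+\,d\lambda\geq-Q/2 .
\end{equation}
This suffices. Indeed, $\rho<2R$ on $N_R(S)$, so $\Vol N_R(S)\leq(2R)^{n-1}Q$. Moreover, $E_i$ meets $\{\zeta>0\}$ only if $i\in J$. The proposition then follows from \eqref{source}, \eqref{upper} and \eqref{lower}.

We choose small constants $\beta_0,\gamma,\beta_1,\eta$ in this order, each depending on $n$ and on the earlier ones. We require $\beta_0\leq\beta(n,1/10)$ and $\eta\leq\min\{\beta_0,\beta(n,\gamma)\}$. By doubling, we may also require that
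\begin{equation}\label{strong}
a_{30}(x)\leq\beta_1\quad\Longrightarrow\quad a_{10}\leq\min\{\beta_0,\beta(n,\gamma)\}\ \text{ on }W(x,20).
\end{equation}
Let $G=\{\zeta\geq e^{40}\rho\}$. For $x\in G$ we have $|\zeta-\zeta(x)|\leq\zeta(x)/2$ on $W(x,35)$. We call $x\in G$ a \emph{neck point} if $a_{10}(x)\leq\beta_0$, and a \emph{strong neck point} if $a_{30}(x)\leq\beta_1$.

\emph{Step 1: the contribution of a neck.}
Take the union of the sets $A_x$ over all neck points $x$. A \emph{neck} is a component $T$ of this union which contains a strong neck point. There are finitely many necks, and they lie in $\{\zeta>0\}$.

By Lemma \ref{neck}, the components of level sets of $\rho$ in $T$ are compact and have product neighborhoods. They therefore form a connected Hausdorff one-manifold. On it, $\rho$ induces a local homeomorphism to $\mathbb R$, which must be injective. Thus $\rho|_T$ is a bundle over an interval with connected fibres. In particular, the number $\vartheta=\vartheta_T$ is the same for all neck points of $T$, however long $T$ is.

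Choose strong neck points $y_T,z_T\in T$ with $\rho(y_T)\leq\rho(z_T)$ such that every strong neck point of $T$ satisfies $0.9\rho(y_T)\leq\rho\leq1.1\rho(z_T)$. Fix a smooth nondecreasing function $f$ with $f=0$ on $[0,0.55]$ and $f=1$ on $[0.6,\infty)$. Define
\[
\chi_T=f\Big(\frac\rho{\rho(y_T)}\Big)-f\Big(\frac\rho{3\rho(z_T)}\Big)\quad\text{on }T,
\]
and extend $\chi_T$ by zero. This function equals $1$ at the strong neck points of $T$, and $\{0<\chi_T<1\}\subseteq A_{y_T}\cup A_{z_T}$.

Take $\phi=\chi_T$ in \eqref{flux}. By Lemma \ref{neck} and \eqref{strong}, each of the two terms of $\chi_T$ contributes $(1+O(\gamma))\vartheta_T$ to the last integral, with opposite signs. Therefore
\[
\int\chi_T\,d\lambda\geq-C\gamma\vartheta_T .
\]

Cover the support of $\chi_T$ by sets $A_x$, for neck points $x\in T$, with multiplicity at most two. Each of them has diameter at most $C\rho(x)$ and satisfies $\nu(A_x)\leq C\beta_0m(A_x)$. Summing a geometric series, we get $|\zeta-\zeta(y_T)|\leq C\rho$ on the support of $\chi_T$. Hence
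\[
\int\chi_T\,|\zeta-\zeta(y_T)|\,d(\nu+n\eta m)\leq C\beta_0\int_T\rho\,dm .
\]
We now fix $\beta_0$ so that $C\beta_0\leq1/4$. With $\Theta=\sum_T(\zeta(y_T)+\zeta(z_T))\vartheta_T$, we obtain
\begin{equation}\label{necks}
\sum_T\int\chi_T\,\zeta\,d\lambda\geq-C\gamma\Theta-Q/4 .
\end{equation}

Put $\chi=1-\sum_T\chi_T$ and $P=\int\chi\zeta_+\,d\nu$. Since the balls $W(x,K)$ are connected, we have the following alternative.

\smallskip
$(*)$ If $\chi(x)>0$, then either $\chi\equiv1$ on $W(x,K)$, or $x\in W(y_T,K+5)\cup W(z_T,K+5)$ for some neck $T$.
\smallskip

\emph{Step 2: the ends of the necks.} We claim that
\begin{equation}\label{ends}
\Theta\leq C(P+Q).
\end{equation}
In each neck $T$, choose a neck point $x$ with $\rho(x)\geq\rho(z_T)$ such that $\rho\leq1.1\rho(x)$ at all neck points of $T$. Then choose $p_T\in A_x$ with $\rho(p_T)=1.9\rho(x)$. This point is not a neck point, and $\chi(p_T)=1$.

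The ball $W(p_T,1/50)$ lies in $T$, and its $m$-measure is comparable to $\vartheta_T$ by doubling. As in Step 1, $\zeta(y_T)+\zeta(z_T)\leq2\zeta(p_T)+C\rho(p_T)$. Moreover $\sum_T\rho(p_T)\vartheta_T\leq CQ$. This disposes of the necks with $p_T\notin G$.

If $p_T\in G$, then $a_{10}(p_T)>\beta_0$. By \eqref{strong}, the second case of $(*)$ is excluded for $K=10$. So $\chi\equiv1$ on $W(p_T,10)$, and
\[
\zeta(p_T)\vartheta_T\leq C\beta_0^{-1}\int_{W(p_T,10)}\chi\zeta\,d\nu .
\]
The balls $W(p_T,1/50)$ are disjoint, so the balls $W(p_T,10)$ have bounded overlap. Summing over $T$ proves \eqref{ends}.

\emph{Step 3: the remaining region.} We claim that
\begin{equation}\label{rest}
\int\chi\zeta_+\,dm\leq C\beta_1^{-1}(P+Q).
\end{equation}
The complement of $G$ contributes at most $e^{40}Q$. The balls $W(y_T,35)$ and $W(z_T,35)$ contribute at most $C\Theta$, to which \eqref{ends} applies.

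Let $x$ be any other point with $\chi(x)>0$. It lies in $G$ but is not a strong neck point, so $a_{30}(x)>\beta_1$. By $(*)$ we have $\chi\equiv1$ on $W(x,30)$. Consequently
\[
\int_{W(x,30)}\zeta\,dm\leq3\beta_1^{-1}\int_{W(x,30)}\chi\zeta\,d\nu .
\]
Sum this over a maximal set of such points which is $1$-separated in $\rho^{-2}h$. Bounded overlap gives \eqref{rest}.

Combining \eqref{necks}, \eqref{ends} and \eqref{rest}, we arrive at
\[
\int\zeta_+\,d\lambda\geq P-C(\gamma+\eta/\beta_1)(P+Q)-Q/4 .
\]
Choose $\gamma$, then $\beta_1$ and then $\eta$ so that $C(\gamma+\eta/\beta_1)\leq1/4$. This proves \eqref{lower}.
\end{proof}

\subsection{Volume comparison}
We first prove a version for neighborhoods of sets.

\begin{prop}\label{sets}
Let $(M^n,g)$ be closed, $n\geq3$. For $\emptyset\neq S\subseteq M$ and $0<r\leq R$,
\[
\frac{\Vol N_R(S)}{R^n}\leq C\,\frac{\Vol N_r(S)}{r^n}+C\int_{N_{40R}(S)}|Rm|^q\,dV .
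\]
\end{prop}

\begin{proof}
Take $\eta$ from Proposition \ref{hardy}, put $\delta=\min\{1/20,\,6^{-7}\eta\}$, and take $\epsilon=\epsilon(n,\delta)$ from Theorem \ref{C}. Let $\mathcal B$ consist of all pairs $(y,r)$ with $y\in S$, together with all pairs $(y,s)$ satisfying
\begin{equation}\label{bad}
s^{-n}\Vol_gB_g(y,s)<\epsilon^{-1}\int_{B_g(y,s)}|Rm_g|^q\,dV_g .
\end{equation}
The radii in $\mathcal B$ have a positive lower bound, because $M$ is compact. Thus
\[
\rr(x)=\inf\{d_g(x,y)+s:(y,s)\in\mathcal B\}
\]
is positive and $1$-Lipschitz. It satisfies \eqref{morrey} by construction. Let $h$ be the metric given by Theorem \ref{C}.

Select pairs $(x_i,r_i)\in\mathcal B$ successively, so that the balls $B_g(x_i,r_i)$ are disjoint and each radius is at most twice the infimum of those still available. The process ends after finitely many steps. Every ball $B_g(y,s)$ from $\mathcal B$ then meets a selected ball with $r_i\leq2s$. Hence
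\[
\min_i\big(d_g(\cdot,x_i)+r_i\big)\leq5\rr .
\]
Define $\rho$ from these pairs and the distance $d_h$. By (ii) we have $\rho\leq6\rr$. So (i) implies the curvature assumption of Proposition \ref{hardy}, and $\rho\leq6R$ on $S$.

On $N_R(S)$ we have $\rr\leq2R$. By (ii), $N_R(S)^+$ lies in the $6R$-neighborhood of $S$ with respect to $h$. Similarly, $\rr(x_i)\leq r_i$ and (ii) give $B_h(x_i,r_i/4)\subseteq B_g(x_i,r_i/3)$, and therefore $B_h(x_i,r_i/4)^+\subseteq B_g(x_i,r_i)$.

Now apply Proposition \ref{hardy} with $6R$ in place of $R$, and use (iii) on both sides. We obtain
\[
\Vol_gN_R(S)\leq CR^n\sum_{i\in J}r_i^{-n}\Vol_gB_g(x_i,r_i).
\]
For $i\in J$ we have $d_h(x_i,S)+r_i<30R$, so $B_g(x_i,r_i)\subseteq N_{40R}(S)$ by (ii). Each of these disjoint balls either has radius $r$ and lies in $N_r(S)$, or satisfies \eqref{bad}. The proposition follows.
\end{proof}

Write $V(s)=\Vol B(x,s)$. Take $S$ to be the closed ball of radius $(j-1)s$ about $x$, with $r=s$ and $R=2s$. For $j\geq1$ this gives
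\begin{equation}\label{step}
V((j+1)s)\leq C_1V(js)+C_1s^n\int_{B(x,(j+79)s)}|Rm|^q\,dV,
\end{equation}
where $C_1=C_1(n)\geq1$.

\begin{proof}[Proof of Theorem \ref{A}]
Choose a compact smooth domain whose interior contains $\overline{B(x,2R)}$. Double it, and extend the metric from a neighborhood of this ball. We may thus assume that $M$ is closed.

Apply \eqref{step} with $s=R/100$ and $j=1,\dots,99$. This yields
\[
V(R)\leq CV(R/100)+CR^n\int_{B(x,2R)}|Rm|^q\,dV ,
\]
which proves \eqref{BG} for $r\geq R/100$. For smaller $r$, estimate $V(R/100)$ by Proposition \ref{sets} with $S=\{x\}$. The last assertion of the theorem follows by letting $r\to0$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s4}

Theorem \ref{A} supplies the lower volume bounds which turn the global hypotheses of Theorem \ref{B} into \eqref{morrey}.

\begin{proof}[Proof of Theorem \ref{B}(a)]
Apply \eqref{BG} with $R=2D$. For small $\epsilon$ the curvature term can be absorbed, and we get
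\[
\Vol B(x,r)\geq c\,(r/D)^n\Vol M\qquad\text{for all }x\in M,\ r\leq D .
\]
Hence \eqref{morrey} holds with $\rr\equiv D$ and with $C\epsilon$ in place of $\epsilon$. Given $\delta\in(0,1)$, for $\epsilon$ small enough Theorem \ref{C} provides a metric $h$ with
\begin{equation}\label{af}
|Rm_h|\leq\delta D^{-2},\qquad|d_h-d_g|\leq2\delta D,\qquad\Vol_hM\geq c\Vol_gM .
\end{equation}
In particular $|Rm_h|\diam(M,h)^2\leq9\delta$. Lemma \ref{pinch}(a) applies once $\delta=\delta(n)$ is small.
\end{proof}

\begin{corollary}\label{flat}
Let $(M_i,g_i)$ be closed $n$-manifolds, $n\geq3$, with $\diam M_i\leq D$, $\Vol M_i\geq v>0$ and $\int_{M_i}|Rm|^{n/2}dV\to0$. Then a subsequence converges to a closed flat $n$-manifold in the Gromov-Hausdorff topology.
\end{corollary}

\begin{proof}
For large $i$ there are metrics $h_i$ satisfying \eqref{af} with $\delta=\delta_i\to0$. They also satisfy the derivative bounds of Theorem \ref{C}(i). By the Cheeger-Gromov compactness theorem, a subsequence of $(M_i,h_i)$ converges to a closed flat $n$-manifold. Since $|d_{h_i}-d_{g_i}|\to0$ uniformly, the original metrics have the same limit.
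\end{proof}

For part (b) we need a lower volume bound which allows a bounded part of the curvature.

\begin{lem}\label{excess}
Given $n\geq3$, $K\geq1$ and $D>0$, there are $\epsilon,c>0$ with the following property. If $M^n$ is closed, $\diam M\leq D$ and
\[
\mathcal E:=\int_M(|Rm|-K)_+^q\,dV\leq\epsilon\Vol M,
\]
then $\Vol B(x,r)\geq c\,r^n\Vol M$ for all $x\in M$ and $r\leq1$.
\end{lem}

\begin{proof}
Fix $x$ and a small $s=s(n,K)\leq 1$. Put $b=4C_1$ and $Y=\max_{j\geq1}b^{-j}V(js)$. Since $|Rm|^q\leq2^qK^q+2^q(|Rm|-K)_+^q$, inequality \eqref{step} gives
\[
Y\leq V(s)+Y/4+C(Ks^2)^qY+Cs^n\mathcal E .
\]
With $k=\lfloor D/s\rfloor+1$ we have $\Vol M\leq b^kY$, and thus $\mathcal E\leq\epsilon b^kY$. Choosing first $s$ and then $\epsilon$ small, we get $Y\leq2V(s)$. In particular $V(2s)\leq CV(s)$ and $\Vol M\leq2b^kV(s)$.

For $r\leq s$, Theorem \ref{A} now yields
\[
V(s)\leq C(s/r)^nV(r)+C\big((Ks^2)^q+\epsilon b^k\big)V(s).
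\]
For suitable $s$ and $\epsilon$ the last term is at most $V(s)/2$. This proves the assertion for $r\leq s$. For $s\leq r\leq1$, use $V(r)\geq V(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(b)]
In this proof $c$ and $C$ may also depend on $D$. Lemma \ref{excess} with $K=|I|$ gives, for $r\leq1$,
\[
r^n\int_{B(x,r)}|Rm|^q\,dV\leq C(r^n+\epsilon)\Vol B(x,r).
\]
Fix a small $\delta=\delta(n)$. If $\epsilon$ is small, Theorem \ref{C} applies with a small constant $\rr=\rr(n,D)$. So the Ricci flow exists on $[0,T]$, where $c\leq T\leq\rr^2$, and it satisfies $|Rm|\leq\delta/t$. Moreover, $g(T)$ has diameter at most $2D+1$ and volume at least $c\Vol_gM$.

Put $Z=Rm-\kappa(t)I$, where $\kappa(t)=\kappa/(1-2(n-1)\kappa t)$. In an evolving orthonormal frame, $(\partial_t-\Delta)Rm$ is a quadratic expression in $Rm$, and $\kappa(t)I$ solves the same equation. Therefore, for small $\iota>0$, the function $y=(|Z|^2+\iota^2)^{1/2}$ satisfies the assumptions of Lemma \ref{weight} with $b=1$ and $c_0=c_0(n)$. The condition $ty\leq2\alpha$ holds because $\delta$ and $\rr$ are small. Taking $\phi=1$ and letting $\iota\to0$, we get
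\[
\int_M|Z|^q\,dV_T\leq C\epsilon\Vol_TM .
\]
At time $T$, both $|Rm|$ and $|\nabla Z|$ are bounded by $C$, by Lemma \ref{shi}. So $|Z|\geq\frac12\max|Z|$ on a ball of radius $c\max|Z|$. The Bishop-Gromov inequality then gives $\max|Z|^{q+n}\leq C\epsilon$. For small $\epsilon$, Lemma \ref{pinch}(b) applies to the metric $|\kappa(T)|\,g(T)$.
\end{proof}

\appendix
\section{Auxiliary results}\label{aux}

The first lemma is Shi's local derivative estimate \cite{Sh}, in the form which is linear in the curvature bound; see \cite[Section 1.4]{CZ}.

\begin{lem}\label{shi}
Suppose that a Ricci flow satisfies $|Rm|\leq A\leq r^{-2}$ on $B_t(x,r)\times[t-r^2,t]$, and that this ball is relatively compact. Then $|\nabla^jRm|(x,t)\leq C(n,j)Ar^{-j}$ for all $j$.
\end{lem}

The next lemma combines Hochard's conformal completion \cite{Ho} with Shi's existence theorem \cite{Sh}; see also \cite{LT}. It needs no injectivity radius bound.

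\begin{lem}\label{hochard}
Let $(U^n,h_0)$ be a Riemannian manifold, possibly incomplete, with $|Rm|\leq r^{-2}$. Then on $\{x\in U:B_{h_0}(x,r)\Subset U\}$ there is a smooth Ricci flow, defined for $0\leq t\leq c(n)r^2$, which starts at $h_0$ and satisfies $|Rm|\leq C(n)r^{-2}$.
\end{lem}

We also use the standard Riemannian mollification, as in \cite{CG}. Fix a radial function $\varphi\geq0$ in $C_c^\infty(B(0,1))$ with integral $1$. The mollification of a bounded measurable function $f$ with radius $r$ is
\begin{equation}\label{moll}
f_r(x)=\int_{T_xM}f(\exp_x(rv))\,\varphi(v)\,dv .
\end{equation}
Suppose that $r^2|Rm|$ is small on a relatively compact ball $B(x,3r)$. After lifting by $\exp_x$, this is an integral operator whose kernel depends continuously in $C^2$ on the lifted metric in $C^5$. Scale invariant bounds on the derivatives of $Rm$ give $|\nabla^jf_r|\leq C_jr^{-j}\sup|f|$. Again no injectivity radius bound is needed.

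Finally, we quote the pointwise pinching theorems.

\begin{lem}\label{pinch}
Let $M^n$ be closed, $n\geq3$, with $\diam M\leq D$.
\begin{enumerate}
\item[(a)] If $D^2\max|\sec|$ is small, depending on $n$, then $M$ is diffeomorphic to an infranilmanifold \cite{Gr1,Ru}.
\item[(b)] If $\kappa=\pm1$ and $\max|\sec-\kappa|$ is small, depending on $n$ and $D$, then $M$ carries a metric of constant curvature $\kappa$. See \cite{BS} for $\kappa=1$ and \cite{Gr2} for $\kappa=-1$.
\end{enumerate}
\end{lem}

\section{Notation}
\begin{itemize}
\item $q=n/2$ and $f_+=\max\{f,0\}$.
\item $Rm$, $\sec$ and $\mathrm{scal}$ are the curvature tensor, the sectional curvature and the scalar curvature. The tensor norm satisfies $|\sec|\leq|Rm|$.
\item $B(x,r)$ is an open ball, and $N_r(S)$ is the open $r$-neighborhood of $S$.
\item $A\Subset U$ means that $A$ has compact closure in $U$.
\item $B_t$, $d_t$, $dV_t$ and $\Vol_t$ refer to the metric $g(t)$ of a Ricci flow $\partial_tg=-2Ric$. Distances are measured inside the domain of the flow.
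\end{itemize}

\begin{thebibliography}{CWY}
\bibitem[AC]{AC} M. Anderson, J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. 1 (1991).
\bibitem[Au]{Au} E. Aubry, \emph{Finiteness of $\pi_1$ and geometric inequalities in almost positive Ricci curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[BS]{BS} S. Brendle, R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009).
\bibitem[CC]{CC} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CCL]{CCL} P.-Y. Chan, E. Chen, M.-C. Lee, \emph{Small curvature concentration and Ricci flow smoothing}, J. Funct. Anal. 282 (2022).
\bibitem[CG]{CG} J. Cheeger, M. Gromov, \emph{Chopping Riemannian manifolds}, in: Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991).
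\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem[CHL]{CHL} P.-Y. Chan, S. Huang, M.-C. Lee, \emph{Manifolds with small curvature concentration}, Ann. PDE 10 (2024).
\bibitem[CM]{CM} A. Chau, A. Martens, \emph{A note on Ricci flow from small curvature concentration and a Morrey-type condition}, arXiv:2603.28976.
\bibitem[CWY]{CWY} E. Chen, G. Wei, R. Ye, \emph{Ricci flow and Gromov almost flat manifolds}, arXiv preprint (2022).
\bibitem[CZ]{CZ} H.-D. Cao, X.-P. Zhu, \emph{Hamilton-Perelman's proof of the Poincar\'e conjecture and the geometrization conjecture}, arXiv:math/0612069.
\bibitem[DPW]{DPW} X. Dai, P. Petersen, G. Wei, \emph{Integral pinching theorems}, Manuscripta Math. 101 (2000).
\bibitem[Ga]{Ga} S. Gallot, \emph{Isoperimetric inequalities based on integral norms of Ricci curvature}, Ast\'erisque 157--158 (1988).
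\bibitem[Gr1]{Gr1} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).
\bibitem[Gr2]{Gr2} M. Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. 13 (1978).
\bibitem[Ho]{Ho} R. Hochard, \emph{Th\'eor\`emes d'existence en temps court du flot de Ricci pour des vari\'et\'es non-compl\`etes, non-effondr\'ees, \`a courbure minor\'ee}, thesis, Universit\'e de Bordeaux (2019).
\bibitem[LL]{LL} M.-C. Lee, T.-K. Lee, \emph{Local mollification of metrics with small curvature concentration}, arXiv:2510.12673.
\bibitem[LT]{LT} M.-C. Lee, P. Topping, \emph{Three-manifolds with non-negatively pinched Ricci curvature}, arXiv:2204.00504.
\bibitem[Ma]{Ma} A. Martens, \emph{Removing scalar curvature assumption for Ricci flow smoothing}, arXiv:2408.11115.
\bibitem[PW]{PW} P. Petersen, G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997).
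\bibitem[RS]{RS} J. Robinson, M. Sier\.z\k{e}ga, \emph{Supersolutions for a class of semilinear heat equations}, Rev. Mat. Complut. 26 (2013).
\bibitem[Ru]{Ru} E. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982).
\bibitem[Sh]{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem[ST]{ST} M. Simon, P. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).
\bibitem[St]{St} J. Streets, \emph{A concentration-collapse decomposition for $L^2$ flow singularities}, Comm. Pure Appl. Math. 69 (2016).
\bibitem[TV]{TV} G. Tian, J. Viaclovsky, \emph{Volume growth, curvature decay, and critical metrics}, Comment. Math. Helv. 83 (2008).
\bibitem[Ya]{Ya} D. Yang, \emph{Convergence of Riemannian manifolds with integral bounds on curvature I}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).
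\bibitem[Ze]{Ze} N. Zerg\"ange, \emph{Convergence of Riemannian $4$-manifolds with $L^2$-curvature bounds}, arXiv preprint (2017).
\end{thebibliography}
\end{document}
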